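# Mach reflection in self-similar potential flow and the detachment criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A plane shock that hits a solid wedge cannot reflect regularly if the wedge angle $\theta$ is below the detachment angle $\theta_d$. We construct single Mach reflection in this range as an exact global self-similar solution of polytropic potential flow, with a triple point, a curved Mach stem and a curved reflected shock. The result is not perturbative. For $\gamma=7/5$ it covers every incident shock with compression ratio at least $5$ and every angle in the nonempty interval $[45^\circ,\theta_d)$. We also show that the pattern ends exactly at $\theta_d$, where the length of the stem is $O(\exp(-\delta/\sqrt{\theta_d-\theta}))$.

## 1 Introduction

### 1.1 The reflection problem

A shock running into a wedge produces one of two basic patterns [BD, N]. In *regular reflection* the incident and reflected shocks meet on the wall. In *Mach reflection* they meet in a *triple point* away from the wall, and a third shock, the *Mach stem*, joins that point to the wall. The classical question is where one pattern gives way to the other. The *detachment criterion* places the transition at the angle where a regularly reflected shock ceases to exist locally. The *sonic criterion* places it slightly earlier, where the flow behind that shock becomes subsonic.

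Elling [E1] proposed to decide this question by constructing exact solutions of potential flow. The regular side of the transition has since been studied in depth (Section 1.4). A complete answer also needs the other side: Mach reflection has to be constructed and followed up to the transition. That is the purpose of this article.

Potential flow has no slip lines, and it was long believed that it therefore has no triple points. Elling [E3] discovered that pure triple shocks do occur for $1<\gamma<3$. We show that they are part of global solutions of the classical wedge problem.

### 1.2 Self-similar reflection

Write $x=(\xi,\eta)$ for position divided by time, $e(\nu)=(\cos\nu,\sin\nu)$, and $J$ for counterclockwise rotation by $\pi/2$. Put $X\times Y=JX\cdot Y$. The gas fills the sector $V$ between the walls $\hat B=\mathbb R_+e(\theta)$ and $\hat A=\mathbb R_+e(\pi)$, where $0<\theta<\pi/2$. The corner is $O=0$.

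At time $0$ a vertical incident shock passes through $O$. On its right is state 0, with density $\rho_0\in(0,1)$ and velocity $v_0=0$. On its left is state 1, with velocity $v_1=(U,0)$ and with density and sound speed normalized to $1$. In similarity coordinates the incident shock lies on a line $\xi=\xi_I$, which meets $\hat B$ in $P=(\xi_I,\xi_I\tan\theta)$.

Three angles, depending only on $\gamma$ and $\rho_0$, are defined by the algebraic shock relations.

- The *detachment angle* $\theta_d$ is the smallest $\theta$ for which a *local regular reflection* exists. This means a shock through $P$ with upstream state 1 and downstream velocity parallel to $\hat B$.
- The *attachment angle* $\theta_a$ is the largest angle by which a steady shock can turn state 1. We set $\theta_a=0$ if $U\le1$.
- The angle $\theta_t$ is the polar angle of the point of the incident shock at which a triple point is exactly sonic. Triple points above that point are subsonic (Proposition 1).

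### 1.3 Results

The notation $\psi,\psi_0,\psi_1,L$ is explained in Section 1.5.

**Definition.** A *single Mach reflection* is a Jordan domain $\Omega\subset V$ and a function $\psi$ on $\overline\Omega$ with the following properties.

- **(M1)** In counterclockwise order, $\partial\Omega$ consists of a segment $B$ from $O$ to a point $F_0\in\hat B$, an arc $S_0\subset V$ (the stem) from $F_0$ to a point $T\in V$, an arc $S_1\subset V$ (the reflected shock) from $T$ to a point $F_1\in\hat A$, and a segment $A$ back to $O$. The arcs are smooth, and $C^1$ up to their endpoints. The four interior angles lie in $(0,\pi)$. The outer normal of $\overline S_i$ is nowhere $(0,-1)$.
- **(M2)** $\psi\in C^{1,\alpha}(\overline\Omega)$ for some $\alpha>0$, and $\psi$ is smooth up to the boundary except at the four corners. For $i=0,1$ we have $\psi=\psi_i$ on $\overline S_i$ and $\psi<\psi_i$ on the rest of $\overline\Omega$.
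- **(M3)** $\psi$ solves self-similar potential flow in $\Omega$, and $L<1$ on $\overline\Omega$.
- **(M4)** $\overline S_i$ is a compressive, nowhere vanishing shock with upstream state $i$.
- **(M5)** The slip condition holds on $A$ and $B$.

**Theorem 1.** *Let $1\le\gamma<3$ and*
$$\max(\theta_a,\theta_t)<\theta<\theta_d. \tag{1.1}$$
*Then a single Mach reflection exists. Seen from $\Omega$, its reflected shock is strictly convex and its stem is strictly concave. Extended by $\min(\psi_0,\psi_1)$ outside $\Omega$, it defines a global Lipschitz weak solution of the time-dependent reflection problem.*

**Theorem 2.** *Let $1\le\gamma<3$.*

1. *If a local regular reflection exists at the angle $\theta$, then no single Mach reflection does.*
2. *Let $\max(\theta_a,\theta_t)<\theta_d$. There are $C,\delta>0$ such that for $\theta<\theta_d$ near $\theta_d$, every single Mach reflection satisfies*
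$$|T-P|+\operatorname{length}(S_0)\le C\exp\big(-\delta/\sqrt{\theta_d-\theta}\,\big).$$

The next result shows that (1.1) holds for common gases.

**Theorem 3.** *We have $\max(\theta_a,\theta_t)<45^\circ<\theta_d$ if $\gamma=7/5$ and $\rho_0\le1/5$. The same holds for each $\gamma\in[7/5,5/3]$ if $\rho_0$ is sufficiently small.*

For these shocks, single Mach reflection exists on an interval of wedge angles that ends exactly at $\theta_d$. Near $\theta_d$ the stem is smaller than any power of $\theta_d-\theta$. So at any finite resolution, regular reflection will appear to persist somewhat past detachment, even without viscosity.

**Remark.** The theorems concern potential flow, not the Euler equations. We make no existence claim for $\theta\le\max(\theta_a,\theta_t)$, where attached shocks or supersonic patches may occur. In particular we do not resolve the von Neumann paradox for weak shocks. We do not prove uniqueness.

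### 1.4 Related work on constructing exact solutions

Chen and Feldman [CF1] constructed regular reflection for $\theta$ near $\pi/2$. Elling [E1] reached the sonic angle for certain parameters, and later found counterexamples to the sonic criterion [E2]. The monograph [CF2] constructs regular reflection for all angles above detachment if $U\le1$. For $U>1$ it does so down to detachment or to an angle at which the shock reaches the corner. Convexity of these shocks is proved in [CFX].

For Mach reflection, S. Chen [C1, C2] proved stability of Mach configurations for the Euler equations; see [CDY] for a recent result and further references. These theorems are local, or perturb a piecewise constant configuration. Nonexistence of pure triple shocks in other models is discussed in [Mo, Se]. We know of no earlier global construction of Mach reflection for the wedge problem in a polytropic gas.

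We borrow several ideas.

- Moving a wall until the solution becomes trivial, and then using degree theory, is the strategy of [E1].
- Proposition 5 adapts the ellipticity principle of Elling and Liu [EL1, EL2]. The curvature argument in Proposition 3 also goes back to [EL2].
- Keeping the shock away from the upstream sonic circle is a step in [E1] and [CF2].
- Using the potential as a coordinate is the partial hodograph method [MT].
- We use classical facts on quasiregular maps [AIM].

### 1.5 Potential flow

Let $\Pi(\rho)=(\rho^{\gamma-1}-1)/(\gamma-1)$, or $\log\rho$ if $\gamma=1$. The sound speed is given by $c^2=1+(\gamma-1)\Pi$. Potential flow is the system
$$\partial_t\rho+\nabla\cdot(\rho\nabla\phi)=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2+\Pi(\rho)=0 .$$
For $\phi=t\psi(x)$ put $v=\nabla\psi=(v^\xi,v^\eta)$, $z=v-x$ and $H=\nabla^2\psi$. Then
$$\Pi(\rho)=x\cdot v-\psi-\tfrac12|v|^2,\qquad \nabla\cdot(\rho z)+2\rho=0 .$$
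For smooth $\psi$ this becomes $(c^2I-zz^T):H=0$. The equation is elliptic where the pseudo-Mach number $L=|z|/c$ is less than $1$.

The two constant states are $\psi_i=v_i\cdot x-\frac12|v_i|^2-\Pi(\rho_i)$, with $\rho_1=1$. The incident shock satisfies
$$\xi_I^2=\frac{-2\Pi(\rho_0)}{1-\rho_0^2},\qquad U=(1-\rho_0)\xi_I,\qquad \psi_1-\psi_0=U(\xi-\xi_I).$$

### 1.6 Potential flow shocks

Consider a point $x$ on a shock with upstream state $i$ and downstream density $\rho>\rho_i$. Let $n=e(\nu)$ be the normal pointing upstream, and let $t=Jn$ from now on. Put $\sigma=(x-v_i)\cdot n$ and $\tau=(x-v_i)\cdot t$. Continuity of $\psi$ gives
$$v=v_i+gn,\qquad z=-mn-\tau t,\qquad m=\sigma-g .$$
The remaining conditions are $\rho m=\rho_i\sigma$ and $\frac12m^2+\Pi(\rho)=\frac12\sigma^2+\Pi(\rho_i)$.

Let $s=\rho^2$, and let $[s,s']$ be the divided difference of $\Pi$ as a function of $s$. For $1\le\gamma<3$ there is $C_\gamma>0$ with
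$$[s,s']=C_\gamma\int_0^\infty\frac{r^{(\gamma-1)/2}\,dr}{(s+r)(s'+r)} . \tag{1.2}$$
We have $\sigma^2=2s[s_i,s]$, $m^2=2s_i[s_i,s]$ and $c^2=2s[s,s]$. Hence $m<c$, and $\sigma$ increases from $c_i$ to $\infty$ with positive derivative in $\rho$.

It follows that $g=g_i(\sigma)$ for a smooth function $g_i$ on $[c_i,\infty)$, with $g_i(c_i)=0$, $g_i'>0$ and $g_i/\sigma\to1$ at infinity. We set $g_i=0$ below $c_i$. Differentiating the shock relations gives
$$g'\,(c^2-m^2)=g\,(m+c^2/\sigma). \tag{1.3}$$

Given $\psi=\psi_i$, the shock relations reduce to
$$G_i(x,v):=|v-v_i|-g_i\Big((x-v_i)\cdot\frac{v-v_i}{|v-v_i|}\Big)=0 .$$
For fixed $x$ the solutions $v$ form the *shock polar*. Its normal is
$$\beta_i=\nabla_vG_i=n-(g'/g)\,\tau\,t .$$
If the shock has curvature $\kappa=\partial_t\nu$, then differentiating $v=v_i+g_i(\sigma)n$ along it gives
$$Ht=\kappa\,(g\,t+g'\tau\,n)=\kappa g\,J\beta_i . \tag{1.4}$$

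Let $e_B=e(\theta)$ and $h=U\sin\theta=-v_1\cdot Je_B$. The function
$$\Lambda(x)=\max_{|n|=1}\big(v_1+g_1((x-v_1)\cdot n)\,n\big)\cdot Je_B$$
is continuous in $x$ and $\theta$. A local regular reflection exists if and only if $\Lambda(P)\ge0$. This fails for small $\theta$, where $|P-v_1|<1$. It holds for $\theta$ near $\pi/2$, as $n=(0,1)$ shows. So $\theta_d$ is well defined, and (1.1) implies
$$\Lambda(P)<0,\qquad\Lambda(0)<0 . \tag{1.5}$$

### 1.7 Triple points

A *triple point at height* $\eta>0$ is a velocity $v$ with $v^\eta>0$ that lies on both shock polars at $x=(\xi_I,\eta)$. Since $\psi_0=\psi_1$ there, the two shocks have the same downstream density $\rho>1$. Let $n_i=e(\nu_i)$ be their normals.

**Proposition 1.** *The heights that carry a triple point form an open half-line, and each carries exactly one. It depends smoothly on $\eta$, and:*

1. *$\rho$ and $|v-v_1|$ are strictly increasing in $\eta$;*
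2. *$0<\nu_0<\nu_1<\arg(x-v_1)<\pi/2$ and $\nu_0<\arg x$, and $\nu_0\to\pi/2$ as $\eta\to\infty$;*
3. *$\beta_0\times\beta_1>0$;*
4. *$L$ decreases strictly from a limit greater than $1$ to $0$.*

*Proof.* Regard the pseudo-velocities $z_0,z_1,z_2=z$ as complex numbers, and put $\rho_2=\rho$. Mass conservation across each of the three shocks says that
$$\rho_jz_j-\rho_kz_k=-\mathrm i\mu_{jk}(z_j-z_k)$$
with real $\mu_{jk}$. Sum these equations around the triangle $z_0z_1z_2$. Since the triangle is nondegenerate, the three $\mu_{jk}$ agree. The incident shock gives their common value $\mu=\eta/\xi_I$. So $z_j=Z/(\rho_j+\mathrm i\mu)$ for some $Z$, and
$$v=\xi_I(\rho-\rho_0)\frac{1+\mathrm i\mu}{\rho+\mathrm i\mu},\qquad v-v_1=\xi_I(\rho-1)\frac{\rho_0+\mathrm i\mu}{\rho+\mathrm i\mu},\qquad x-v_1=\xi_I(\rho_0+\mathrm i\mu). \tag{1.6}$$

Bernoulli's law says that $\Pi(\rho_j)+|Z|^2/(2(s_j+\mu^2))$ does not depend on $j$. Equivalently,
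$$2[s_j,s_k]=\frac{|Z|^2}{(s_j+\mu^2)(s_k+\mu^2)}\qquad(j\ne k).$$
For the pair $0,1$ this holds already. What remains is the single equation
$$\frac{s_1+\mu^2}{s_0+\mu^2}=\mathcal R(s):=\frac{[s_0,s]}{[s_1,s]},\qquad s_1=1. \tag{1.7}$$
Conversely, (1.6) and (1.7) define a triple point.

By (1.2), $\mathcal R(s)$ is the mean of the decreasing function $(s_1+r)/(s_0+r)$ for the probability measure proportional to $r^{(\gamma-1)/2}dr/((s_1+r)(s+r))$. So $1<\mathcal R<s_1/s_0$. Moreover $\mathcal R'(s)$ is the covariance of that function with the increasing function $-1/(s+r)$, so $\mathcal R'<0$. Thus (1.7) determines $\mu>0$ as a function of $s>1$, with positive derivative.

As $s\to\infty$ we have $\mathcal R-1\sim-\Pi(\rho_0)/\Pi(\rho)$. So $\mu^2$ is comparable to $\Pi(\rho)$, which gives $\mu\to\infty$ and $\mu/\rho\to0$. With (1.6), this proves the first assertions, 1 and 2.

For 3, put $N_i=(m_i+g_i/g_i')n_i$ and $\hat\beta_i=(g_i/g_i')\beta_i=z+N_i$. Let a dot denote $d/d\eta$. Differentiating $G_i=0$ gives $\hat\beta_i\cdot\dot v=v^\eta>0$ for both $i$. Hence $\dot v=kJ(N_0-N_1)$ for some $k$. Since $kN_0\times N_1=N_1\cdot\dot v>0$ by 1, we have $k>0$. Finally $k\,\hat\beta_0\times\hat\beta_1=\hat\beta_1\cdot\dot v>0$.

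For 4, let $s_0,s_1,s$ all vary. The number $-\mu^2$ is the pole of the Möbius function that interpolates $\Pi$ at these three points, so it is symmetric in them. The covariance argument did not use the position of $s$. Hence $\mu$ increases in each variable. The formulas
$$|z|^2=2[s_0,s](s_0+\mu^2)=2[s_1,s](s_1+\mu^2) \tag{1.8}$$
show that $L$ increases in $s_1$ and in $s_0$. Since $L$ is homogeneous of degree $0$ in $(s_0,s_1,s)$, it decreases in $s$. As $s\downarrow1$, (1.8) gives $L^2\to\lim(1+\mu^2)>1$. As $s\to\infty$ it gives $L^2=O(\Pi^2/(sc^2))\to0$. ∎

Thus $\tan\theta_t$ is the value of $\mu$ at which $L=1$.

*Proof of Theorem 3.* Let a shock have upstream state 1 and upstream pseudo-speed $q$. It turns $z$ by an angle whose tangent is
$$\frac{|\tau|(\sigma-m)}{\tau^2+\sigma m}\le\tfrac12\big(\rho^{1/2}-\rho^{-1/2}\big).$$
Bernoulli's law gives $\rho^{\gamma-1}\le1+\frac{\gamma-1}2q^2$. At $O$ we have $q^2=U^2<2/(\gamma-1)$, so $\rho^{1/2}<2^{5/4}<2.38<1+\sqrt2$. Hence $\theta_a<45^\circ$.

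At $P$, let $\mu=\tan\theta\le1$ and $\rho_0\le1/5$. Then $q^2=\xi_I^2(\rho_0^2+\mu^2)$. If $\mu<\rho_0$, then $q<1$ and there is no shock. Otherwise the turning angle required for regular reflection has tangent
$$\frac{\mu(1-\rho_0)}{\rho_0+\mu^2}\ge\frac{1-\rho_0}{1+\rho_0},\qquad\text{while}\qquad \rho^{\gamma-1}\le2-\rho_0^{\gamma-1}+\frac{2\rho_0^2}{1-\rho_0^2}.$$
For small $\rho_0$ these are incompatible, as at $O$.

For $\gamma=7/5$ and $\rho_0\le1/5$, use $\rho_0^{2/5}\ge2.6\rho_0$. It gives $\rho^{2/5}\le2-2.18\rho_0$, and then $\rho^{1/2}\le2.38(1-1.3\rho_0)$ by convexity. The available tangent is therefore at most $0.98-1.82\rho_0$, which is less than $(1-\rho_0)/(1+\rho_0)$. In both cases $\theta_d>45^\circ$.

It remains to find a subsonic triple point with $\mu<1$. For $\gamma=7/5$ take $s=(5/4)^5$, so that $2\Pi=c^2=5/4$. At $\rho_0=1/5$ we have $-2\Pi(\rho_0)>2.37$, which gives $\mathcal R>1.97>2/(1+s_0)$ and hence $\mu<1$. This persists for smaller $\rho_0$, because $\mu$ increases in $s_0$. By (1.8), $L^2=(1+\mu^2)/(s-1)<1$.

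For general $\gamma$ take $s=2/(\gamma-1)\in[3,5]$ and let $\rho_0\to0$. Then $\mathcal R\to(1-1/s)/(1-s^{-1/s})$. This exceeds $2$, because $s^{1/s}(1+1/s)\le\frac43\,3^{1/3}<2$. In the limit (1.7) and (1.8) give $L^2=\mu^2<1$. ∎

## 2 Construction of the flow

We deform the problem into one with an explicit solution. The shock relations and the incident shock stay fixed throughout, so Proposition 1 always applies. First the equation is deformed into Laplace's equation. Then the wall $\hat A$ is moved until a constant state solves the problem.

Two arguments drive the a priori estimates. A Schwarz–Christoffel formula for the map $x\mapsto v$ gives the shape of both shocks and an $L^2$ bound for $H$. That bound, combined with (1.5), keeps the triple point off the wall. A degree argument then carries the explicit solution back to the physical problem.

### 2.1 Parameter set and definitions

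Assume (1.1). Every height $\eta\ge\eta_P:=\xi_I\tan\theta$ carries a triple point with $L<1$. By Proposition 1 there are a first height $\eta_*>\eta_P$ and a last height $\overline\eta$ at which $\nu_0=\theta$.

Let $T_*=(\xi_I,\eta_*)$. Let $v_*$ be the triple point there, $n_i^*$ its normals, and $\nu_*=\nu_1(\eta_*)\in(\theta,\pi/2)$. Let $\psi_*$ be the affine function with gradient $v_*$ that equals $\psi_0$ at $T_*$.

The parameters are $K\in[0,\infty]$, $\nu_A\in[\nu_*,\pi]$ and $l\ge0$. Put
$$O=-l\,e_B,\qquad e_A=e(\nu_A),\qquad\omega=\nu_A-\theta .$$
The walls are now $\hat B=O+\mathbb R_+e_B$ and $\hat A=O+\mathbb R_+e_A$, and $V$ is the sector between them. The distances to the two wall lines are
$$a=(x-O)\times e_A,\qquad b=x\cdot Je_B .$$

A *solution* is a pair $(\Omega,\psi)$ that satisfies (M1), (M2), (M4) and, in place of (M3) and (M5),
$$\Big(I-\frac{zz^T}{c^2+K}\Big):H=0,\qquad |z|^2<c^2+K\ \text{ on }\overline\Omega, \tag{2.1}$$
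$$v\cdot Je_B=0\ \text{ on }B,\qquad (v-v_1)\cdot Je_A=0\ \text{ on }A . \tag{2.2}$$
Here $c^2=1+(\gamma-1)(x\cdot v-\psi-\frac12|v|^2)$. For $K=\infty$, (2.1) means $\Delta\psi=0$.

We follow a path $\lambda\in[0,1]$, along which $1/(1+K)$, $\nu_A$ and $l$ are smooth. It starts at the physical values $(K,\nu_A,l)=(0,\pi,0)$ and has four stages:

- **I.** $K$ increases to $\infty$.
- **II.** $\nu_A$ decreases to $\pi/2$.
- **III.** $l$ increases to $l_*$.
- **IV.** $\nu_A$ decreases to $\nu_*$.

Choose $l_*$ so large that, in stage IV, $a>0$ on the compact triangle
$$D=\{\xi\ge\xi_I,\ b\ge0,\ \eta\le\overline\eta\}.$$
In the other stages this is automatic.

From now on $\delta$ and $C$ are positive constants that may change from line to line. They depend neither on $\lambda$ nor on the solution. We write
$$w_i=\psi_i-\psi\ge0,\qquad E=(v-v_1)\cdot e_A .$$

The following facts are immediate from the definition.

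- Since $w_1-w_0=U(\xi-\xi_I)$, the point $T$ lies on the incident shock, above $P$. The arc $S_0$ lies to its right and $S_1$ to its left.
- The corner at $T$ is convex, so $Uv^\eta=v\times(v-v_1)>0$ there. Hence $v(T)$ is the triple point of Proposition 1.
- By (2.2), $n=e_B$ at $F_0$ and $n=e_A$ at $F_1$. At $O$ we have $v=v_1+(h/\sin\omega)e_A=(U\sin\nu_A/\sin\omega)e_B$.
- On the shocks, $\nu$ has a continuous branch with values in $(-\pi/2,3\pi/2)$.

Let $\beta$ denote $\beta_i$ on $S_i$, and the outer unit normal on the walls. On each side $\beta$ points outward, and $dv$ is parallel to $J\beta$ by (1.4) and (2.2). If $\beta^-$ and $\beta^+$ are its values before and after a corner, then
$$\beta^-\times\beta^+>0 . \tag{2.3}$$
Indeed this product is $1$ at $F_0$ and $F_1$, it is $\sin\omega$ at $O$, and it is positive at $T$ by Proposition 1.

We will use one elementary maximum principle several times.

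**(MP)** If $w\in C^1(\overline\Omega)$ is harmonic and its outer normal derivative is $\le0$ on the walls, then $w$ attains its maximum on $\overline S_0\cup\overline S_1$.

To see this, let $M$ be the maximum over the shocks and test with $(w-M)_+$.

### 2.2 Velocity and shock normal control

By ellipticity, $|H|^2\le-k\det H$ for some $k$, which for now may depend on the solution. So the complex conjugate $\overline v$ is quasiregular. Unless it is constant, it is an open map. Moreover, by the Stoilow factorization [AIM],
$$\overline v=\Phi\circ\Xi,$$
where $\Xi$ maps $\Omega$ quasiconformally onto the unit disc and $\Phi$ is holomorphic. Since $\Omega$ is a quasidisc, $\Xi$ and $\Xi^{-1}$ are Hölder continuous up to the boundary.

**Proposition 2.** *Number the sides $B,S_0,S_1,A$ by $j=0,1,2,3$, and assume that $v$ is not constant. There is a sign $\pm$ such that, as side $j$ is traversed counterclockwise, $v$ moves strictly monotonically in the direction $\pm(-1)^jJ\beta$.*

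*Proof.* Along the boundary choose $\vartheta=\arg\beta$ within $\pi/2$ of the angle of the outer normal. Its total increase is $2\pi$. Its jump at a corner lies in $(-\pi,2\pi)$ and has positive sine by (2.3). So the jump lies in $(0,\pi)$.

On the circle $\zeta=e^{\mathrm i\varphi}$, consider the function that equals $j\pi-\vartheta-\varphi$ on the image of side $j$. It is piecewise Hölder continuous. Its total increase, including the four jumps, is $4\pi-2\pi-2\pi=0$, and the jumps are all upward.

Let $W$ be holomorphic in the disc with this imaginary part on the circle. Then $W$ is continuous up to the four open arcs. Because the jumps are upward, $e^{-W}$ is bounded. Put
$$\Psi=\Phi'e^{-W}.$$

On each open arc, $\Phi$ has locally bounded variation, and $\mathrm ie^{\mathrm i\vartheta}d\Phi$ is a real measure. The function $\partial_\varphi\Phi(re^{\mathrm i\varphi})$ is the Poisson integral of the distribution $d\Phi$. So it converges to $d\Phi$ as $r\uparrow1$, weakly in the sense of measures, locally on the arc. Hence $\operatorname{Im}\Psi\to0$ in distributions there, and $\Psi$ extends across the arc by Schwarz reflection.

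Since $\Phi$ is Hölder continuous, $|\Psi|\le k'\,|1-|\zeta||^{\alpha'-1}$ near the circle, for some $k',\alpha'>0$. The integral of $|\Psi|$ over a circle of radius $r$ about one of the four corner points is therefore $O(r^{\alpha'})$. So these singularities are removable.

Thus $\Psi$ is holomorphic on the Riemann sphere. It is a real constant, and it is not zero. On side $j$ we obtain
$$dv=-\Psi\,|e^W|\,(-1)^j\,\mathrm ie^{\mathrm i\vartheta}\,d\varphi .\qquad∎$$

**Proposition 3.** *Every solution has the following properties.*

1. *Along $S_0$, $\nu$ decreases from $\theta$ to $\nu_0(T)$. Along $S_1$, it increases from $\nu_1(T)$ to $\nu_A$. The function $v\cdot e_B$ increases along $B$, and $E$ increases along $A$. All four are strictly monotone unless $v$ is constant.*
2. *$\overline S_0\subset D$, and $\Omega_-:=\Omega\cap\{\xi<\xi_I\}$ is convex.*
3. *$v^\eta\ge0$ and $v\cdot Je_B\le0$ in $\overline\Omega$.*

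*In stage IV, moreover, $\psi\ge\psi_*$.*

*Proof.* By (1.4), assertion 1 says that the sign in Proposition 2 is $+$. The sign $-$ would give $\nu_0(T)>\theta$ and $\nu_1(T)>\nu_A$. In stages I–III this is impossible, since $\nu_1<\pi/2\le\nu_A$.

In stage IV, the harmonic function $w=\psi-\psi_*$ has normal derivative $0$ on $B$. On $A$ its outer normal derivative is $|v_*-v_1|\sin(\nu_A-\nu_*)\ge0$. Suppose that $w$ has a negative minimum. By (MP) it is attained on a shock. On $\overline S_i$,
$$w=-|v_*-v_i|\,(x-T_*)\cdot n_i^* . \tag{2.4}$$

Suppose first that the minimum point is not $T$. Then $\partial_tw=0$ there; at $F_0$ and $F_1$ this follows from the sign of the wall derivative. So $n=\pm n_i^*$. If $n=n_i^*$, then $\sigma$ exceeds its value at $T_*$ by (2.4), and $\partial_nw=g-|v_*-v_i|>0$. If $n=-n_i^*$, then $\partial_nw>0$ trivially. Both contradict minimality.

If the minimum point is $T$, then $T$ lies above $T_*$, and $v_*=v+k_0n_0+k_1n_1$ with $k_0,k_1\ge0$. Since $n_0\cdot n_1>0$, we get $|v_*-v_1|\ge|v(T)-v_1|$. This contradicts part 1 of Proposition 1.

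So $\psi\ge\psi_*$. By (2.4), $T$ is not above $T_*$, and hence $\nu_0(T)\le\theta$. This proves 1.

In every stage, $\nu_0(T)\le\theta$ bounds the height of $T$ by $\overline\eta$. Along $S_0$ we have $\partial_t\eta=\cos\nu>0$. Together with 1 this gives 2.

By 1, $v^\eta\ge0$ on $\partial\Omega$, and so in $\Omega$ by openness of $v$. Put $e=Je_B$. By 1, $v\cdot e\le0$ on $\overline A\cup\overline B\cup\overline S_0$. So a positive maximum of $v\cdot e$ would be attained at a point of $S_1$, where necessarily $n\cdot e>0$.

Since $|H|$ is controlled by $|He|$ through the equation, $v\cdot e$ solves a linear elliptic equation without zeroth order term. By Hopf's lemma, $He$ is a positive multiple of $n$ at the maximum. So
$$e\cdot He>0,\qquad e\cdot Ht=0,\qquad t\cdot Ht=\kappa g\ge0 .$$
Since $e$ and $t$ are independent, $H$ is positive semidefinite and nonzero. This contradicts (2.1). ∎

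For $\lambda=0$, hypothesis (1.1) was not used in the proofs of Proposition 2, of parts 1 and 3, or of the convexity of $\Omega_-$.

### 2.3 Shock strength

The triple point ranges over the compact set of heights $[\eta_P,\overline\eta]$. Hence $\nu\ge\delta$ on both shocks.

At $F_1$ we have $g=E\le h/\sin\omega$. So $\sigma$ is bounded there, and therefore $|F_1|\le C$. The convex arc $S_1$ turns by at most $\pi-\delta$, so it is bounded too. Thus $|x|\le C$ and $|v|\le C$, first on $\partial\Omega$ and then in $\Omega$.

**Proposition 4.** *We have $\sigma\ge c_i+\delta$ on $\overline S_i$. Moreover*
$$\max(E,v^\eta)\ge\delta\quad\text{in }\overline\Omega . \tag{2.5}$$

*Proof.* On $S_0$ we have $x\in D$ and $0<\nu\le\theta$. So $\sigma\ge P\cdot n\ge\xi_I>c_0$.

For $S_1$ we use a barrier. Let $r=|x-v_1|$, so that $r\ge h$ in $\overline V$. Since $P$ carries a triple point, $|P-v_1|>1$. Put
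$$R=1+\varrho,\qquad q(r)=\epsilon\,(1+2\varrho-r)^{3/4}e^{-10r/h},\qquad u(r)=\int_r^Rq .$$
We claim that $r\ge R$ on $S_1$, and may assume $h<R$. Choose $\epsilon$ small, and then $\varrho$ much smaller, so that $R<\min(2,|P-v_1|)$ and
$$2\varrho+2g_1(R)\le q\le\min(h/2,\,1/10)\quad\text{on }[h,R].$$
This is possible because $g_1(R)=O(\varrho)$. Then $1-r+q\ge1+2\varrho-r$, and so
$$\big(1-(r-q)^2\big)(-q')\ge(1+r-q)\Big(\frac34+\frac{10(1+2\varrho-r)}h\Big)q>\frac qr . \tag{2.6}$$
For the last step, treat $r\ge0.9$ and $r\le0.9$ separately.

Suppose that $u-w_1$ has a positive maximum over $\overline\Omega\cap\{r\le R\}$. It is attained where $r<R$, and hence not on $\overline S_0\subset D$. We exclude the other locations.

- On $B$ the inward normal derivative of $u-w_1$ is at least $h-q>0$. At $O$ the same holds for the derivative in direction $e_A$.
- On $\overline S_1$ we have $\partial_n(u-w_1)=g_1(\sigma)-q\sigma/r\le g_1(R)-q/2<0$.
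- On $A$ we have $(x-v_1)\cdot Je_A=l\sin\omega+U\sin\nu_A\ge0$. So the outer derivative of $u-w_1$ is $\le0$. At a maximum the gradient therefore vanishes and the Hessian is $\le0$, just as in the interior.
- At a point where $\nabla w_1=\nabla u$ and $\nabla^2w_1\ge\nabla^2u$, the vector $z$ is radial with $|z|=r-q$. Also $c^2=1+(\gamma-1)(w_1+rq-q^2/2)\ge1$. The equation for $w_1$ then gives $0\ge(1-(r-q)^2)(-q')-q/r$, contrary to (2.6).

So $w_1\ge u$, which proves the claim.

Along $S_1$ we have $d\sigma/d\nu=\tau$, and $\tau\ge0$ at $F_1$. So $\sigma$ attains its minimum at $T$, or at a point where $\tau=0$ and hence $\sigma=r\ge R$. This proves the first assertion.

For (2.5), consider the four sides.

- On $S_0$ we have $v^\eta=g\sin\nu\ge\delta$.
- On $S_1$ the same holds unless $\nu$ is near $\pi$. In that case $E\ge\delta$, since $\nu\le\nu_A\le\pi$.
- On $A$ we have $E\ge E(F_1)\ge\delta$.
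- On $B$, $v$ is a multiple of $e_B$ with $|v|\ge U\sin\nu_A$. So $v^\eta$ is small only if $v$ is small and $\nu_A$ is near $\pi$. In that case $E$ is near $U$.

Thus $v(\partial\Omega)$ misses the unbounded convex set $\{E<\delta,\ v^\eta<\delta\}$. By openness, so does $v(\overline\Omega)$. ∎

### 2.4 Pseudo-Mach number control

**Proposition 5.** *For $K<\infty$ we have $Q:=|z|^2-c^2-K\le-\delta$ in $\overline\Omega$. In all stages,*
$$|H|^2\le-C\det H,\qquad\int_\Omega|H|^2\le C . \tag{2.7}$$

*Proof.* Let $K<\infty$, and write $\Gamma=c^2+K$. We have
$$\nabla c^2=-(\gamma-1)Hz,\qquad\nabla Q=(\gamma+1)Hz-2z .$$
Consider a point at which $Q$ is maximal.

*Interior.* If $z=0$, choose axes that diagonalize $H$ with $H_{22}\le0$. Then $Q_{22}=(H_{22}-1)((\gamma+1)H_{22}-2)>0$, which is impossible.

If $z\neq0$, let $z$ point along the first axis. From $\nabla Q=0$ we get $H_{11}=2/(\gamma+1)$ and $H_{12}=0$, and hence $H_{22}\le0$. Put $\mathcal A=\Gamma I-zz^T$. Differentiating $\mathcal A:H=0$ along the first axis gives
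$$\mathcal A:\nabla^2(\partial_1\psi)=(\gamma-1)|z|H_{11}H_{22}.$$
Therefore
$$\mathcal A:\nabla^2Q=2(\gamma-1)|z|^2H_{22}+\Gamma(H_{22}-1)\big((\gamma+1)H_{22}-2\big)\ge2\Gamma>0,$$
which is again impossible.

*Walls.* In stage I, even reflection across a wall produces a $C^2$ solution, which is then smooth. So points of $A$ and $B$ count as interior points.

*Corners.* At $T$ we have $Q\le-\delta$ by Proposition 1 and $\theta>\theta_t$. At $F_0$ and $F_1$ we have $\tau=0$, so $Q\le m^2-c^2\le-\delta$ by Proposition 4. At $O$ we have $z=0$ and $\Pi=w_1+U^2/2>0$, so $Q\le-1$.

*Shocks.* Put $Y=\Gamma-m^2\ge\delta$. Suppose the maximum is $Q=-\epsilon$ with $\epsilon$ small, so that $\tau^2=Y-\epsilon>0$. By (1.4), the condition $Q_t=0$ gives
$$(\gamma+1)\,\kappa\,(g+mg')=2 .$$
The equation gives $YH_{nn}=\kappa\big(2m\tau^2g'-(m^2+\epsilon)g\big)$. Substituting into $Q_n=2m-(\gamma+1)(mH_{nn}+\tau H_{nt})$, we find
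$$\frac{g+mg'}2\,Q_n=\frac\Gamma Y\,(mg-g'Y)+\epsilon\Big(g'+\frac{2m^2g'+mg}Y\Big).$$
By (1.3), $mg-g'Y\le-gc^2/\sigma$. Since $\Gamma\ge Y$, the right side is at most $-\delta+C\epsilon$. At a maximum $Q_n\ge0$, so $\epsilon\ge\delta$.

Since $z$ is bounded, (2.1) is uniformly elliptic. This is the first part of (2.7).

By Proposition 3, the curve $v|_{\partial\Omega}$ has length at most $C$: it is monotone on the walls, and $|dv|\le C|d\nu|$ on the shocks. The isoperimetric inequality for $\Phi$ then bounds $\int_\Omega|\det H|=\int|\Phi'|^2$. ∎

### 2.5 Corner bounds

**Proposition 6.** *We have $|T-P|\ge\delta$ and $|F_1-O|\ge\delta$.*

*Proof.* By (1.5) there is a small $r_0>0$ such that $v\cdot Je_B\le-\delta$ at all points of $S_1$ within distance $r_0$ of $P$ or of $0$.

Let $|T-P|<r<r_0$. Follow the circle of radius $r$ about $P$ into $\Omega_-$, starting on $B$. It must leave $\Omega_-$ through $S_1$. Along this arc $v\cdot Je_B$ changes by at least $\delta$, so the integral of $|H|^2$ over the arc is at least $\delta/r$. Integration in $r$ gives
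$$\delta\log\frac{r_0}{|T-P|}\le\int_\Omega|H|^2\le C .$$

In stages I and II we have $O=0$, and the same argument applies to circles about $O$ with $|F_1|<r<r_0$. In stages III and IV we have $\nu_A\le\pi/2$. Convexity of $\Omega_-$ then gives $|F_1-O|\ge(P-O)\cdot e_A\ge\delta$. ∎

We record what this means for the shape of $\Omega$. On $S_1$, convexity gives
$$(x-P)\cdot n\ge\max\{(T-P)\cdot n,\ (O-P)\cdot n\}\ge\delta .$$
On $S_0$ we have $\arg(x-P)\in[\theta,\pi/2]$ and $\nu\in[\delta,\theta]$. Concavity gives $(x-T)\cdot n_0(T)\ge0$. So $|x-P|\ge\delta$, and again $(x-P)\cdot n\ge\delta$.

Hence $\Omega$ is star-shaped with respect to a ball of fixed radius near $P$. Its corners are uniformly separated. So there are uniformly bi-Lipschitz maps of $\overline\Omega$ onto the closed disc that take the corners to four fixed points.

We also have $a\ge\delta$ on $S_0$. On $S_1$ we have $b\ge\delta$, because $\partial_tb=\cos(\nu-\theta)$ can change sign only from $+$ to $-$.

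**Proposition 7.** *The velocities of all solutions have a common modulus of continuity.*

*Proof.* Transfer $v$ to the closed disc, and fix a point of it. Let $\varrho$ be small. By (2.7) there is $r\in(\varrho,\sqrt\varrho)$ such that $v$ oscillates by at most $C|\log\varrho|^{-1/2}$ on the arc of radius $r$ about that point. By the maximum principle, it remains to bound the oscillation on the piece of $\partial\Omega$ that the arc cuts off, if there is one.

On a short piece of one side, the oscillation is small as soon as the two end values are close. This follows from the monotonicity in Proposition 3. On the shocks we also use that $\nu$ is a Lipschitz function of $v$, and that $v$ is a Lipschitz function of $(x,\nu)$. This settles all points except the corners.

At a corner, the two end values lie on different sides and are close to each other. So they satisfy both boundary conditions of the corner up to a small error. In the compact range of velocities allowed by Propositions 3 and 4, these two conditions have exactly one solution. At $T$ this is Proposition 1. At $F_0$ and $F_1$ the normal must be $e_B$ or $e_A$, which fixes $g$. At $O$ two lines cross.

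By compactness, both end values are therefore uniformly close to the value at the corner. Now apply the previous paragraph to each of the two sides. ∎

**Proposition 8.** *We have $w_i\ge\delta\operatorname{dist}(x,S_i)$. Moreover,*
$$b+w_1\ge\delta,\qquad w_0+a\,v^\eta\ge\delta,\qquad\text{and}\qquad a\ge\delta,\ v^\eta\ge\delta\ \text{ wherever }E<\delta . \tag{2.8}$$

*Proof.* Points of $\overline\Omega$ with small $a$ are close to $A$, where $E\ge\delta$. So the last assertion follows from (2.5) and Proposition 7.

Let $r=\operatorname{dist}(x,S_0\cup S_1)$. Move from $x$ in the direction $e_A$ if $E\ge\delta$, and in the direction $(0,1)$ otherwise. For a distance $\min(r,\delta)$ we stay in $\overline\Omega$, and $w_1$ decreases at a rate at least $\delta$. So $w_1\ge\delta r$.

Where $\xi\le\xi_I$ we have $w_0\ge w_1$. Where $\xi\ge\xi_I$, move in the direction $e_B$ until $\overline S_0$ is reached. By part 3 of Proposition 3, $w_0$ does not increase. Near $S_0$ it decreases at a rate at least $\delta$. So $w_0\ge\delta r$ as well.

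On the shock $S_{1-i}$ we have $w_i=U|\xi-\xi_I|\ge\delta|x-T|$. Indeed $\partial_t\xi=-\sin\nu\le0$ along both shocks, and $\sin\nu\ge\delta$ near $T$. Since $w_i$ is uniformly Lipschitz, the first assertion follows.

The remaining inequalities follow because $b\ge\delta$ on $S_1$, while $a\ge\delta$ and $v^\eta\ge\delta$ near $S_0$. ∎

### 2.6 Function set

Let $\square=[0,1]^2$ and $\hat a=a/(a+\epsilon_0)$, where $\epsilon_0>0$ is fixed below. Consider the region of $(x,\psi)$-space in which $a,b,w_0,w_1\ge0$, $\hat a+w_0>0$ and $b+w_1>0$. On it we use the coordinates
$$y_1=\frac{\hat a}{\hat a+w_0},\qquad y_2=\frac b{b+w_1},\qquad f=b+w_1 .$$

These define a diffeomorphism onto a relatively open subset of $\square\times(0,\infty)$, depending smoothly on $\lambda$. Indeed, $y_2$ and $f$ determine $b$ and $w_1$. The relation $w_1-w_0=U(\xi-\xi_I)$ then determines $w_0+(U\cos\theta/\sin\omega)\,a$. For fixed $y_1$, this quantity has positive derivative with respect to $\hat a+w_0$.

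**Proposition 9.** *For small $\epsilon_0$, the graph of every solution is the graph of a function $f=f(y)$ on $\square$. The sides $B,S_0,S_1,A$ correspond to the four sides of $\square$. The maps $x\mapsto y$ are uniformly bi-Lipschitz and orientation preserving, and the functions $f$ form a precompact subset of $C^1(\square)$.*

*Proof.* Write $\hat a'=d\hat a/da$. The Jacobian of $x\mapsto y$, multiplied by $(\hat a+w_0)^2(b+w_1)^2$, equals
$$w_1\big(\hat a'w_0\sin\omega+\hat a\,v\cdot e_B\big)+b\big(\hat a'w_0E+U\hat a\,v^\eta\big).$$
By part 3 of Proposition 3, $v\cdot e_B\ge v^\eta\sin\theta$. So the first bracket is uniformly positive by (2.8), and so is the second where $E\ge\delta$.

Elsewhere $a\ge\delta$ and $v^\eta\ge\delta$, and $\hat a'/\hat a\le\epsilon_0/a^2$. So the second bracket is uniformly positive there too, once $\epsilon_0$ is fixed small enough. Since $b+w_1\ge\delta$, the Jacobian is at least $\delta$.

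The map takes interior to interior and sides to sides. It is a proper local diffeomorphism onto a simply connected set, and hence a diffeomorphism. The uniform statements follow from Proposition 7. ∎

Let $p>2$; it is fixed in Section 2.7. Let $\mathcal U$ be the set of $(\lambda,f)\in[0,1]\times W^{2,p}(\square)$ with the following properties.

- The graph of $f$ lies in the range of the coordinates.
- The induced map $X:y\mapsto x$ is injective and has positive Jacobian.
- The function $\psi$ induced on $X(\square)$ satisfies the inequality in (2.1).
- On $\overline S_i$ we have $\sigma>c_i$ and $n\neq(0,-1)$.

The set $\mathcal U$ is open, since $W^{2,p}$ embeds in $C^1$. Define
$$\mathcal F:\mathcal U\to L^p(\square)\times\prod_{j=0}^3W^{1-1/p,p}(\text{side }j).$$
Its components are the left sides of the equations (2.1), (2.2) and $G_i=0$, pulled back by $X$. They have the form
$$\tilde{\mathcal A}(\lambda,y,f,\nabla f):\nabla^2f+\tilde R(\lambda,y,f,\nabla f),\qquad\tilde G_j(\lambda,y,f,\nabla f),$$
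with smooth $\tilde{\mathcal A},\tilde R,\tilde G_j$. Since $p>2$, the map $\mathcal F$ is smooth.

Let $k=\partial_f\psi-v\cdot\partial_fx$, where the derivatives are those of the coordinate map. This number does not vanish, and changing the sign of $\mathcal F$ we may assume it is positive. The chain rule shows that $\tilde{\mathcal A}$ is the matrix in (2.1), transformed by $(DX)^{-1}$ and multiplied by $k$. It also shows that
$$\tilde\beta_j:=\partial\tilde G_j/\partial(\nabla f)=k\,(DX)^{-1}\beta .$$
So ellipticity, obliqueness and (2.3) carry over to $\square$.

A zero of $\mathcal F$ is $C^{1,1-2/p}$. Away from the corners it is smooth, by difference quotients and the standard $W^{2,p}$ and Schauder estimates for oblique problems. So every zero is a solution in the sense of Section 2.1.

Propositions 3–9 therefore apply to all zeros. They give uniform bounds for ellipticity, obliqueness and (2.3) on $\square$. These bounds do not depend on $p$.

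### 2.7 Regularity and compactness

**Proposition 10.** *For each $M\ge1$ there is $p>2$ with the following property. Let $\tilde{\mathcal A}$ be continuous on $\square$ with $M^{-1}\le\tilde{\mathcal A}\le M$. Let $\tilde\beta_j\in W^{1-1/p,p}(\text{side }j)$ satisfy $M^{-1}\le|\tilde\beta_j|\le M$, and $|\tilde\beta_j\times\tilde\beta_{j+1}|\ge M^{-1}$ at the corners. Then for all $w\in W^{2,p}(\square)$,*
$$\|w\|_{W^{2,p}}\le C\Big(\|\tilde{\mathcal A}:\nabla^2w\|_{L^p}+\sum_j\|\tilde\beta_j\cdot\nabla w\|_{W^{1-1/p,p}}+\|w\|_{C^1}\Big).$$
*Here $C$ depends on $M$, on the modulus of continuity of $\tilde{\mathcal A}$, and on the norms of the $\tilde\beta_j$.*

*Proof.* By a partition of unity and freezing of coefficients, it suffices to treat constant $\tilde{\mathcal A},\tilde\beta_1,\tilde\beta_2$ and compactly supported $w$ on a closed quadrant. Side points and interior points are special cases, since a second vector may then be chosen freely.

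Let $u_j\in W^{1,p}$ be compactly supported extensions of the traces of $\tilde\beta_j\cdot\nabla w$ on side $j$. Put
$$Z_j=\tilde\beta_j\cdot\nabla w-u_j,\qquad \mathcal E=|\tilde{\mathcal A}:\nabla^2w|+|\nabla u_1|+|\nabla u_2| .$$
Ellipticity gives
$$|DZ|^2\le\pm C\det DZ+C\mathcal E^2$$
with a fixed sign and $C=C(M)$.

Extend $Z_j$ oddly across side $j$ and evenly across the other side. The extension is in $W^{1,p}$, and the inequality persists on the whole plane. After complex conjugation if necessary, it yields
$$|\overline\partial Z|\le k_M|\partial Z|+C\mathcal E,\qquad k_M<1 .$$
The norm of the Beurling transform $\overline\partial Z\mapsto\partial Z$ on $L^p$ tends to $1$ as $p\to2$ [AIM]. So $\|DZ\|_{L^p}\le C\|\mathcal E\|_{L^p}$ for $p$ near $2$. This last step is Bojarski's argument. ∎

We fix $M$ large in terms of the uniform bounds of Section 2.6, and take the corresponding $p$.

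**Proposition 11.** *The set $\mathcal F^{-1}(0)$ is compact. At each of its points, $\partial_f\mathcal F$ is a Fredholm operator of index $0$.*

*Proof.* Take a sequence of zeros $(\lambda_k,f_k)$. By Proposition 9 we may assume that it converges in $[0,1]\times C^1(\square)$. The limit satisfies the conditions that define $\mathcal U$, by Propositions 3, 4, 5, 8 and 9.

Let $\chi$ be a cutoff with small support. Freeze $\tilde{\mathcal A}$ and $\tilde\beta_j$ at their limit values at a point of that support, and apply the constant coefficient estimate to $\chi f_k$. Up to terms bounded in $W^{1,p}$, the boundary data are the traces of
$$\chi\big(\tilde\beta_j\cdot\nabla f_k-\tilde G_j(\lambda_k,y,f_k,\nabla f_k)\big).$$
Given $\epsilon>0$, the gradient of this expression is at most $\epsilon|\nabla^2(\chi f_k)|+C_\chi$, if the support is small and $k$ is large. The interior term obeys the same bound. Absorbing the small terms, we see that $f_k$ is bounded in $W^{2,p}$.

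Now subtract the equations for $f_k$ and $f_{k'}$. The difference solves a linear problem whose coefficients satisfy the hypotheses of Proposition 10 uniformly. Its data tend to $0$, by the $C^1$ convergence and the $W^{2,p}$ bound. So $f_k$ converges in $W^{2,p}$.

The lower order terms of $\partial_f\mathcal F$ are compact operators. By Proposition 10, its principal part has finite-dimensional kernel and closed range.

Normalize each $\tilde\beta_j$ to have outer normal component $1$. Deform $\tilde{\mathcal A}$ linearly to $I$, and multiply the tangential components of the $\tilde\beta_j$ by a factor that goes from $1$ to $0$. At a corner, the product in (2.3) is a monotone function of this factor. It is positive at the start and equals $1$ at the end. So Proposition 10 applies throughout, and the index is constant.

At the end we have the Neumann problem for the Laplacian on a square. It has index $0$, as even reflection shows. ∎

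### 2.8 Existence of solutions

At $\lambda=1$ we have $K=\infty$ and $e_A=n_1^*$, and $e_B=n_0^*$ by the choice of $T_*$. Drop the perpendiculars from $T_*$ to the two walls. Since $\omega<\pi/2$, they cut a quadrilateral out of $V$. On this quadrilateral $\psi_*$ is a solution.

**Proposition 12.** *For $\lambda=1$ this is the only solution, and $\partial_f\mathcal F$ is invertible there.*

*Proof.* A solution with constant $v$ has $\nu_0(T)=\theta$, and $T$ is not above $T_*$. So $T=T_*$ and $\psi=\psi_*$.

For any other solution $\nu_0(T)<\theta$, so $T$ lies below $T_*$. Then $w=\psi-\psi_*$ has a positive maximum. Its normal derivative vanishes on both walls, so by (MP) the maximum is attained on a shock.

At a maximum point other than $T$ we have $\partial_tw=0$. All normal angles lie in $(0,\pi/2)$, so $n=n_i^*$. By (2.4), $\sigma$ is smaller than at $T_*$. Hence $\partial_nw<0$, a contradiction.

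At $T$ we would have $v_*=v-k_0n_0-k_1n_1$ with $k_0,k_1\ge0$. This gives $n_0\times v_*\le0$, contrary to $\nu_0(T)<\theta=\arg v_*$. So the solution is unique.

Now take an element of the kernel of $\partial_f\mathcal F$, and let $w$ be the corresponding variation of $\psi$ at fixed $x$. It is the kernel element multiplied by the smooth nonvanishing factor $k$ of Section 2.6. The shocks are displaced by $-w/g$ in the direction $n$. So $w\in C^1(\overline\Omega)$ is harmonic, has zero normal derivative on the walls, and satisfies
$$\beta_i\cdot\nabla w+(g'/g)\,w=0\quad\text{on }\overline S_i .$$

Suppose that $w$ has a positive maximum. By (MP) it is attained on a shock, where then $\beta_i\cdot\nabla w<0$. Away from $T$ this is impossible, since $\nabla w$ is a nonnegative multiple of $n$.

At $T$ we have $\nabla w=k_0n_0+k_1n_1$ with $k_0,k_1\ge0$, and
$$k_0+k_1\,\beta_0\cdot n_1<0,\qquad k_1+k_0\,\beta_1\cdot n_0<0 .$$
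These inequalities force $(\beta_0\cdot n_1)(\beta_1\cdot n_0)>1$. However,
$$1-(\beta_0\cdot n_1)(\beta_1\cdot n_0)=(\beta_0\times\beta_1)(n_0\times n_1)>0 .$$
The same argument applies to $-w$. So the kernel is trivial, and the index is $0$. ∎

### 2.9 Construction of the entire flow

*Proof of Theorem 1.* We use Smale's degree modulo $2$. By [Sm], a smooth Fredholm map between separable Banach spaces is locally proper, and its regular values are residual.

By Proposition 11, $\mathcal F$ is therefore Fredholm and proper on a closed neighborhood $\mathcal N\subset\mathcal U$ of its zero set. Small values are not attained on the relative boundary of $\mathcal N$. By Proposition 12, each small value is attained exactly once in $\mathcal N$ at $\lambda=1$.

Choose a small value that is regular for $\mathcal F$ and for its restrictions to $\lambda=0$ and $\lambda=1$. Its preimage in $\mathcal N$ is a compact one-dimensional manifold with boundary in $\{\lambda=0\}\cup\{\lambda=1\}$. The number of boundary points is even, so one of them has $\lambda=0$. Let the value tend to $0$. By properness we obtain a zero of $\mathcal F$ with $\lambda=0$.

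This zero is a single Mach reflection. Its velocity is not constant, since $\nu_1(T)<\pi/2<\nu_A$. So Proposition 3 gives strict convexity of $S_1$ and strict concavity of $S_0$.

Extend $\psi$ by $\min(\psi_0,\psi_1)$ to $\overline V\setminus\overline\Omega$. The extension is Lipschitz. It satisfies the slip condition on both walls. It satisfies the shock relations on $S_0$, on $S_1$, and on the incident shock above $T$, and all three shocks are compressive. Integration by parts in the three regions gives
$$\int_V\big(\rho\,z\cdot\nabla\chi-2\rho\chi\big)\,dx=0\qquad\text{for all }\chi\in C_c^\infty(\overline V).$$
Hence $\phi=t\psi$ is a weak solution of the time-dependent problem. Since $\Omega$ is bounded, it attains the initial data. ∎

### 2.10 The transition

*Proof of Theorem 2.* Consider any single Mach reflection. For $\theta<\nu\le\pi$ put
$$\underline g(\nu)=g_1\big((P-v_1)\cdot e(\nu)\big),\qquad\overline g(\nu)=\frac h{\sin(\nu-\theta)} .$$
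These are the distances from $v_1$, in the direction $e(\nu)$, to the shock polar at $P$ and to the line $\mathbb Re_B$. A local regular reflection exists if and only if $\underline g(\nu)\ge\overline g(\nu)$ for some such $\nu$. Angles in $[\pi,\pi+\theta)$ contribute nothing, since $(P-v_1)\cdot e(\nu)<0$ there.

For $\nu\ge\nu_1(T)$, let $\hat g(\nu)$ be the value of $g$ at the point of $\overline S_1$ with normal $e(\nu)$. By Proposition 3,
$$g_1\big((T-v_1)\cdot e(\nu)\big)\le\hat g(\nu)\le\overline g(\nu). \tag{2.9}$$
The inequality between the outer terms also holds for $\theta<\nu<\nu_1(T)$. Indeed, by part 2 of Proposition 1, the left side is nondecreasing and the right side is decreasing on that interval.

Since $T$ lies strictly above $P$, it follows that $\underline g<\overline g$ for all $\nu$. This proves part 1.

For part 2, let $d=\theta_d-\theta\downarrow0$. The bounds of Sections 2.3 and 2.4 are uniform in $d$. So is the bound $|F_1|\ge\delta$, which uses only $\Lambda(0)<0$. We proceed in three steps.

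*Step 1: the stem collapses.* At $\theta=\theta_d$ we have $\underline g\le\overline g$, with equality at some $\nu_R\in(\theta_d,\pi)$. Applying (2.9) at $\nu_R$ shows that
$$\epsilon:=|T-P|\to0 .$$
By Proposition 3, the length of $S_0$ is at most $C\epsilon$.

Let $\nu_0,\nu_1$ now refer to the triple point at $P$ for $\theta=\theta_d$. If $\nu_R\le\nu_1$, monotonicity would give $\underline g(\nu_1)\ge\overline g(\nu_1)$. This means $\nu_0\ge\theta_d$, contrary to Proposition 1. So $\nu_R>\nu_1$.

*Step 2: the velocities pass through a narrow neck.* By (2.5), the function $\Theta=\arg(v-v_1)\in[0,\pi]$ is well defined, and $|\nabla\Theta|\le C|H|$.

The set $v(\overline S_0)$ approaches the arc $\nu_0\le\nu\le\theta_d$ of the state 0 polar at $P$. This arc starts on the state 1 polar, and it leaves the interior side of that polar because $\beta_1\cdot J\beta_0>0$. It never returns, since the triple point is unique.

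The arc lies in the sector $0<\arg v\le\theta_d$. The part of the ray $v_1+\mathbb R_+e(\nu_R)$ in this sector lies inside or on the state 1 polar. So the arc misses the ray. Hence, for small $d$,
$$\Theta\le\nu_R-\delta\quad\text{on }\overline S_0 .$$

Choose a smooth $\chi$ with values in $[0,1]$, supported in $|\nu-\nu_R|\le\sqrt d$, with $\int\chi\,d\nu\ge\sqrt d$. Then $\chi(\Theta)$ vanishes near $\overline S_0$, and near $\overline A$, where $\Theta=\pi$.

Near $(\nu_R,\theta_d)$ the function $\overline g-\underline g$ is smooth in $(\nu,\theta)$. For $\theta=\theta_d$ it has a minimum equal to $0$ at $\nu_R$. So on the support of $\chi$,
$$0\le\overline g-\hat g\le\overline g-\underline g\le Cd .$$
On $B$ we have $|v-v_1|=\overline g(\Theta)$, and on $S_1$ we have $|v-v_1|=\hat g(\Theta)$. Apply Stokes' theorem to the form $\frac12|v-v_1|^2\chi(\Theta)\,d\Theta$. With (2.7) this gives
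$$\int_\Omega\chi(\Theta)|H|^2\le C\int_\Omega\chi(\Theta)|\det H|=\frac C2\int\chi\,(\overline g^{\,2}-\hat g^2)\,d\nu\le Cd^{3/2}. \tag{2.10}$$

*Step 3: a capacity estimate.* The chord $TF_1$ separates $S_1$ from $P$. We have $b(T)=\epsilon\cos\theta$ and $b(F_1)\ge\delta$. Hence $b\ge\delta(|x-P|+\epsilon)$ on $S_1$. For a suitable $C$, the function
$$u=\min\Big(1,\frac{Cb}{|x-P|+\epsilon}\Big)$$
therefore equals $0$ on $B$ and $1$ on $S_1$. It satisfies $\int_\Omega|\nabla u|^2\le C\log(1/\epsilon)$.

By Stokes' theorem, the Cauchy–Schwarz inequality and (2.10),
$$\sqrt d\le\int_{\partial\Omega}u\,\chi(\Theta)\,d\Theta=\int_\Omega\chi(\Theta)\,du\wedge d\Theta\le C\,d^{3/4}\sqrt{\log(1/\epsilon)} .$$
Thus $\log(1/\epsilon)\ge\delta/\sqrt d$, which proves part 2. ∎
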